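\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\zrp}{\textsc{zrp}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\Xo}{X^{\mathrm{out}}}
\newcommand{\Xn}{X^{\mathrm{in}}}
\newcommand{\vs}{\varsigma}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The spectral gap of every attractive zero range process}
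\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, the spectral gap of the zero range process with non-decreasing rates. The jump matrix and the number of particles are arbitrary, the rates may depend on the site, and no regularity or growth condition is imposed. The answer involves a single explicit random walk: the relaxation time of the system is comparable to the relaxation time of this walk plus a normalized hitting time. This turns the one-sided comparison of Hermon and Salez into a two-sided reduction to one particle, which needs no mean-field estimate as input. The hitting time cannot be omitted, and the Hermon--Salez bound can be off by a factor as large as the number of sites.
\end{abstract}

\section{Introduction}
In Spitzer's zero-range process (\textbf{ZRP}) \cite{Spitzer}, $m\ge1$ identical particles move on a finite set $V$, $|V|\ge2$, and interact only when they share a site. Let $\Omega_k$ be the set of all $\eta\in\Z_+^V$ with $\sum_x\eta(x)=k$. The process lives on $\Omega_m$ and has two parameters:
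\begin{itemize}
\item the \emph{kinetics} $\mathbf r$: a site $x$ holding $k\ge1$ particles releases one at rate $r(x,k)>0$, and $r(x,0)=0$;
\item the \emph{geometry} $P$: an irreducible stochastic matrix on $V$, with invariant law $\pi$, which selects the destination of the released particle.
\end{itemize}
Its generator and its stationary law are
\begin{equation}
(\cL f)(\eta)=\sum_{x,y}r(x,\eta(x))P(x,y)\bigl(f(\eta-\delta_x+\delta_y)-f(\eta)\bigr),
\qquad
\mu(\eta)\propto\prod_{x}\prod_{k=1}^{\eta(x)}\frac{\pi(x)}{r(x,k)}.
\end{equation}
The process is \emph{attractive} if $k\mapsto r(x,k)$ is non-decreasing for every $x$. We write $\cE_{\zrp(P,\mathbf r,m)}(f)=-\mu(f\cL f)$ and $\cE_P(\psi)=\frac12\sum_{x,y}\pi(x)P(x,y)(\psi(x)-\psi(y))^2$ for the Dirichlet forms. The Poincar\'e constants are
\begin{equation}
\lambda(\zrp(P,\mathbf r,m))=\min_f\frac{\cE_{\zrp(P,\mathbf r,m)}(f)}{\Var_\mu(f)},
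\qquad
\lambda(P)=\min_\psi\frac{\cE_P(\psi)}{\Var_\pi(\psi)}.
\end{equation}
Extrema of such ratios are always taken over non-constant functions. These constants are the spectral gaps when $P$ is reversible, which we do not assume.

Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}, states that the interchange process has the spectral gap of one particle; see \cite{CQS} for recent results of this kind. For the \textbf{ZRP}, Hermon and Salez \cite{HS} proved that if $P$ and $Q$ have the same invariant law, then
\begin{equation}\label{HS1}
\min_f\frac{\cE_{\zrp(P,\mathbf r,m)}(f)}{\cE_{\zrp(Q,\mathbf r,m)}(f)}=\min_\psi\frac{\cE_P(\psi)}{\cE_Q(\psi)}.
\end{equation}
With the mean-field matrix $\Pi(x,y)=\pi(y)$ in the role of $Q$, this gives
\begin{equation}\label{HS2}
\lambda(\zrp(P,\mathbf r,m))\ \ge\ \lambda(P)\,\lambda(\zrp(\Pi,\mathbf r,m)).
\end{equation}

This falls short of a reduction to one particle in two respects. First, the last factor still concerns $m$ particles. It has been estimated for particular kinetics, mostly with $\pi$ uniform: Lipschitz rates increasing at infinity \cite{Caputo} (see \cite{LSV,Jan} for boxes of $\Z^d$), uniformly increasing rates \cite{BCDP}, unit rates \cite{Morris}, and homogeneous monotone rates, bounded \cite{HS2} or sublinear \cite{Tran}, at bounded density. The rates $k^\gamma$, $0<\gamma<1$, were treated on boxes by Nagahata \cite{Nag}. Second, (\ref{HS2}) is only a lower bound, and we shall see that it does not always have the right order.

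In this paper we remove both limitations for all attractive processes.

\section{Results}
From now on the process is attractive. The symbols $\lesssim$ and $\asymp$ hide universal constants.

For $0<\varphi<\min_x\sup_k r(x,k)/\pi(x)$, let $\nu_x$ be the law on $\Z_+$ given by
\begin{equation}
\nu_x(j)\propto\prod_{k=1}^j\frac{\varphi\,\pi(x)}{r(x,k)},
\end{equation}
and let $\rho_x$ and $\sigma_x^2$ be its mean and variance. The sum of the means increases continuously from $0$ to $\infty$ with $\varphi$. We fix $\varphi$ by the condition
\begin{equation}
\sum_{x}\rho_x=m+\frac12,\qquad\text{and we set}\qquad
\Sigma=\sum_x\sigma_x^2,\qquad O=\Bigl\{x:\rho_x\ge\frac12\Bigr\}.
\end{equation}
The \emph{effective particle} is the continuous-time walk on $V$ which jumps from $x$ to $y$ at rate
\begin{equation}
\frac{\varphi}{\sigma_x^2}\cdot\frac{\pi(x)P(x,y)+\pi(y)P(y,x)}2 .
\end{equation}
When $P$ is reversible, this is the $P$-walk run at speed $\varphi\pi(x)/\sigma_x^2$. In all cases it is reversible for $\pi_\star(x)=\sigma_x^2/\Sigma$. Let $\trel$ be the inverse of its spectral gap. Let $\thit=\max_{x\in O}\E_{\pi_\star}[\tau_x]$, where $\tau_x$ is its hitting time of $x$ and $\max\emptyset=0$.

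\begin{theorem}\label{main}
For every irreducible $P$, every $m\ge1$ and all non-decreasing rates $\mathbf r$,
\begin{equation}
\frac1{\lambda(\zrp(P,\mathbf r,m))}\ \asymp\ \trel+\frac{\thit}{\Sigma}.
\end{equation}
\end{theorem}

The effective particle has Dirichlet form $\varphi\cE_P/\Sigma$. With $\bar\psi=\pi_\star(\psi)$, the extremal characterizations of relaxation and hitting times \cite[Chapter 3]{AF} therefore read
\begin{equation}\label{var}
\trel=\max_\psi\frac{\sum_x\sigma_x^2(\psi(x)-\bar\psi)^2}{\varphi\,\cE_P(\psi)},
\qquad
\frac{\thit}{\Sigma}=\max_\psi\frac{\max_{x\in O}(\psi(x)-\bar\psi)^2}{\varphi\,\cE_P(\psi)}.
\end{equation}
So Theorem \ref{main} is an analogue of (\ref{HS1}) in which the variance itself replaces the second Dirichlet form:
\begin{equation}
\min_f\frac{\cE_{\zrp(P,\mathbf r,m)}(f)}{\Var_\mu(f)}\ \asymp\
\min_\psi\frac{\varphi\,\cE_P(\psi)}{\sum_x\sigma_x^2(\psi(x)-\bar\psi)^2+\max_{x\in O}(\psi(x)-\bar\psi)^2}.
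\end{equation}
In particular, the Poincar\'e constants of two attractive processes can be compared at the level of one particle even if their invariant laws, rates and numbers of particles all differ.

By (\ref{var}), $\thit/\Sigma\le\trel/\min_{x\in O}\sigma_x^2$. The hitting time thus matters only if some site is \emph{saturated}, that is, occupied by an almost deterministic number of particles. This requires a steep increase of the rates. Indeed, suppose that $r(x,k+1)\le D\,r(x,k)$ for all $k\ge1$. Then $\nu_x(k-1)\nu_x(k+1)\ge\nu_x(k)^2/D$, and Lemma \ref{lc}(a) below gives $\sigma_x^2\gtrsim D^{-1/2}$ if $x\in O$.

\begin{corollary}[Rates with bounded ratios]
If $r(x,k+1)\le D\,r(x,k)$ for all $x$ and all $k\ge1$, then $\trel\lesssim1/\lambda(\zrp(P,\mathbf r,m))\lesssim\sqrt D\,\trel$.
\end{corollary}

For unit rates the speed is $(1-\varphi\pi(x))^2$. This extends the estimate $\lambda(P)(1+m/|V|)^{-2}$ of \cite{HS,Morris} to matrices that are not doubly stochastic.

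Next, let $P$ be an $n\times n$ doubly stochastic matrix and let $r(x,k)=r(k)$. All sites then have the same mean $\rho=(m+\frac12)/n$ and the same variance $\sigma^2$. Put $\thit(P)=\max_x\E_\pi[\tau_x]$, computed for the walk with jump rates $\frac12(P+P^\top)$. We have $\thit(P)\le n/\lambda(P)$ and $\thit(\Pi)=n-1$. Applying Theorem \ref{main} to $P$ and to $\Pi$ gives the following.

\begin{corollary}[Homogeneous rates]\label{hom}
For every non-decreasing $r(\cdot)$ and every doubly stochastic $P$,
\begin{equation}
\frac1{\lambda(\zrp(P,r,m))}\asymp\frac1\varphi\left(\frac{n\sigma^2}{\lambda(P)}+\thit(P)\,\mathbf 1_{\rho\ge1/2}\right).
\end{equation}
Hence the two sides of (\ref{HS2}) have the same order if $\rho<\frac12$, while for $\rho\ge\frac12$,
\begin{equation}\label{loss}
\frac{\lambda(P)\,\lambda(\zrp(\Pi,r,m))}{\lambda(\zrp(P,r,m))}\asymp(1\wedge\sigma^2)+\frac{\lambda(P)\,\thit(P)}n.
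\end{equation}
For a given $r(\cdot)$, the bound (\ref{HS2}) has the right order uniformly in $n,P,m$ if and only if $\sup_{k\ge1}r(k+1)/r(k)<\infty$.
\end{corollary}

For the last assertion, bounded ratios keep $\sigma^2$ away from $0$ when $\rho\ge\frac12$. Conversely, if $r(k+1)/r(k)$ is large, then at $\varphi/n=\sqrt{r(k)r(k+1)}$ the mean is close to $k$ and the variance is small. Let $n\to\infty$ with $\rho$ converging to this mean, and take simple random walk on the cycle. The last term of (\ref{loss}) is then of order $1/n$.

The extreme case is $r(1)=1$ and $r(k)=R$ for $k\ge2$, with $R\to\infty$. A released particle then runs on until it finds an empty site, as in the long-range exclusion process. For $m<n$ we have $\varphi/n\to\rho/(1-\rho)$ and $\sigma^2\to\rho(1-\rho)$, and Corollary \ref{hom} takes the following form.

\begin{corollary}[Saturated kinetics]
For these rates, with $m=n-h$, $1\le h<n$, and $R$ large enough in terms of $n$,
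\begin{equation}
\frac1{\lambda(\zrp(P,r,m))}\asymp\frac{h^2}{n^2\lambda(P)}+\frac{h\,\thit(P)}{n^2}.
\end{equation}
\end{corollary}

Take $h=1$ on a torus of fixed dimension $d$ with $n$ sites. The gap is of order $1$, $n/\log n$ or $n$ according as $d=1$, $d=2$ or $d\ge3$. The bound (\ref{HS2}) is of order $n^{1-2/d}$, which is too small in every dimension. The gap $1/\trel$ of the effective particle is of order $n^{2-2/d}$, which is too large for $d\ge2$.

We end with two remarks and a question.

\begin{remark}[Method]
We start from the Dirichlet form identity of \cite{HS}. We use a Bochner identity, as Boudou, Caputo, Dai Pra and Posta \cite{BCDP} did for uniformly increasing rates. Its curvature term $r(x,k+1)-r(x,k)$ may now vanish for most $k$, so we keep the second-order term and bound the sum of the two from below. This is done with bounded flows, built from Stein kernels and a convex Lyapunov function. Saturated sites are grouped into small blocks along the paths of a killed random walk. When no site is saturated, Theorem \ref{main} resembles the Kannan--Lov\'asz--Simonovits inequality; see \cite{BKL} for that inequality and \cite{BM} for conservative systems of continuous spins. We do not use these results.
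\end{remark}

\begin{remark}[Monotonicity]
The theorem fails for general rates. Take two sites, $P(x,y)=\frac12$, $m=2$, and $r(k)=1/\eps$ for odd $k$, $r(k)=\eps$ for even $k\ge2$. As $\eps\to0$, both $\varphi$ and $\sigma^2$ stay of order one, while the gap is $O(\eps)$.
\end{remark}

\begin{question}
Does Theorem \ref{main} hold, with constants depending on $D$, if each $\nu_x$ is only within a factor $D$ of a log-concave sequence?
\end{question}

\section{Proofs}
Write $\lambda=\lambda(\zrp(P,\mathbf r,m))$ and $T=\trel+\thit/\Sigma$. We prove $\lambda T\gtrsim1$ in Sections \ref{s:geo}--\ref{s:boch} and $\lambda T\lesssim1$ in Section \ref{s:up}. The universal constants $c_0,\delta,c_1,K,\Sigma_0$ are fixed in this order, and implicit constants may depend on those already fixed.

\subsection{Preliminaries}
Let $\nu=\bigotimes_x\nu_x$, extended by zero to $\Z^V$, so that $\mu=\nu(\cdot\,|\,\Omega_m)$. For functions on $\Omega_k$ we use the unnormalized product $\langle f,g\rangle_\nu=\sum_{\eta\in\Omega_k}\nu(\eta)f(\eta)g(\eta)$ and its norm $\|\cdot\|$. Brackets without a subscript are Euclidean. Put $f_\xi(x)=f(\xi+\delta_x)$. Since $\nu(\xi+\delta_x)r(x,\xi(x)+1)=\varphi\pi(x)\nu(\xi)$, we have the identity of \cite{HS}:
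\begin{equation}\label{id}
\cE_{\zrp(P,\mathbf r,m)}(f)=\frac{\varphi}{\nu(\Omega_m)}\sum_{\xi\in\Omega_{m-1}}\nu(\xi)\,\cE_P(f_\xi).
\end{equation}

For non-empty $Z\subset V$, let $\nu_Z,\rho_Z,\sigma_Z^2$ be the law, mean and variance of $\eta(Z)=\sum_{x\in Z}\eta(x)$ under $\nu$. Set
\[
\ell_Z=1\vee\sigma_Z,\qquad q_Z(j)=\frac{\nu_Z(j-1)}{\nu_Z(j)},\qquad \Delta_x(j)=q_x(j+1)-q_x(j).
\]
Attractiveness says that $q_x(j)=r(x,j)/(\varphi\pi(x))$ is non-decreasing, that is, $\nu_x$ is log-concave. Convolution preserves this property, so every $q_Z$ is non-decreasing. As for any integer-valued variable,
\begin{equation}\label{int}
\operatorname{dist}(\rho_Z,\Z)\le2\sigma_Z^2;\qquad\text{in particular,}\quad\Sigma\ge\tfrac14.
\end{equation}

We use Efron's theorem \cite{Efron}: the law of independent log-concave integer variables, conditioned on their sum, increases stochastically with that sum. Two consecutive conditional laws on $Z$ can thus be coupled by adding one particle. In other words, there are probability vectors $\chi(\xi,\cdot)$ on $Z$, depending only on $\xi|_Z$, such that
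\begin{equation}\label{efron}
\sum_{z\in Z}\nu(\eta-\delta_z)\,\chi(\eta-\delta_z,z)=q_Z(\eta(Z))\,\nu(\eta).
\end{equation}
The following facts are standard.

\begin{lemma}[Log-concave laws]\label{lc}
There is a universal $c_0\in(0,1)$ with the following property. Let $p$ be a positive log-concave law on $\Z_+$, with mean $\rho$, variance $\sigma^2$ and a mode $k$. Put $\ell=1\vee\sigma$.
\begin{itemize}
\item[(a)] $p(k)\asymp1/\ell$, and $p(k+i)\lesssim(1\wedge\sigma^2)e^{-c_0|i|/\ell}p(k)$ for $i\ne0$. Hence $|\rho-k|\lesssim\sigma^2/\ell$.
\item[(b)] $p(j)\gtrsim1/\ell$ for all integers $j$ with $|j-\rho|\le\frac12\vee c_0\sigma$.
\item[(c)] For $|\theta|\le c_0/(2\ell)$, the law proportional to $e^{\theta j}p(j)$ has variance $\asymp\sigma^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $n$ be the size of the interval $I=\{j:p(j)\ge p(k)/2\}$. Log-concavity gives $p(k+i)\le2^{-\lfloor|i|/n\rfloor}p(k)$. So $p(k)\asymp1/n$, and $\sigma\asymp n$ if $n\ge2$. If $n=1$, put $b=\max p(k\pm1)/p(k)<\frac12$. Then $p(k+i)\le b^{|i|}p(k)$ and $\sigma^2\asymp b$. This proves (a). The tilt in (c) changes $p$ by bounded factors on $I\cup\{k\pm1\}$ and preserves the tail bound with $c_0/2$ in place of $c_0$, which proves (c).

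If $\sigma$ is below a small constant, (b) concerns only $j=k$. Otherwise, let $J$ have law $p$. By (a), $\E(J-\rho)^4\lesssim\sigma^4$, so H\"older's inequality gives $\E(J-\rho)_+=\E(J-\rho)_-\gtrsim\sigma$. By the Paley--Zygmund inequality and the tail bound, there are integers $j_\pm$ with $\pm(j_\pm-\rho)\gtrsim\sigma$ and $p(j_\pm)\gtrsim1/\ell$. Unimodality gives (b), after decreasing $c_0$.
\end{proof}

Fix a mode $k_x$ of each $\nu_x$, and view $k=(k_x)$ as a configuration. By (a), we can choose $\delta\in(0,\frac12)$ such that $\sigma_Z^2\le2\delta$ implies $\nu(\eta=k\text{ on }Z)\ge\frac23$ and $|\rho_x-k_x|<\frac12$ on $Z$. Call $x$ \emph{thin} if $\sigma_x^2\le\delta$. A thin site has $q_x(k_x)\le1$ and $q_x(k_x+1)\ge2$, so
\begin{equation}\label{thin}
\Delta_x(k_x)\ge\tfrac12q_x(k_x+1)\gtrsim\sigma_x^{-2}.
\end{equation}
A thin site is \emph{vacant} if $k_x=0$, and \emph{saturated} otherwise. The set $S$ of saturated sites is contained in $O$.

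\subsection{Localizing the geometry}\label{s:geo}
We first replace $T\varphi\cE_P$ by a smaller quadratic form, whose dual is a sum of terms that each involve either one site or a set of small variance. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\begin{lemma}[Block decomposition]\label{geo}
There is a matrix $\Gamma=\int vv^\top\omega(dv)$ on $S$, with $\Gamma_{xx}\lesssim1$, where $\omega$ is a measure on vectors $v\in\R_+^S$ whose support $Z$ satisfies $\sigma_Z^2\le2\delta$, such that the following holds. The matrix $G=\Gamma\oplus\operatorname{diag}(\sigma_x^{-2})_{x\notin S}$ is positive definite, and for all $X,\psi\in\R^V$,
\begin{gather}
\frac1\Sigma\Bigl(\sum_xX_x\Bigr)^2\ \lesssim\ \langle X,GX\rangle\ \lesssim\ \sum_x\frac{X_x^2}{\sigma_x^2},\label{G1}\\
\cB(\psi):=\min_{c\in\R}\langle\psi-c,G^{-1}(\psi-c)\rangle\ \lesssim\ T\varphi\,\cE_P(\psi).\label{G2}
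\end{gather}
\end{lemma}
\begin{proof}
Let $M$ be the symmetric matrix of the form $T\varphi\cE_P(\psi)+\sum_x\sigma_x^2\psi(x)^2$. Then $-M$ generates a walk killed at rate $\sigma_x^2$ at $x$. Its Green function $\mathsf g=M^{-1}$ has non-negative entries, and $\sum_y\mathsf g_{xy}\sigma_y^2=1$. For $x\in O$, (\ref{var}) and $\Sigma\ge\frac14$ give
\[
\psi(x)^2\le2(\psi(x)-\bar\psi)^2+2\bar\psi^2\le8\langle\psi,M\psi\rangle .
\]
Thus $\mathsf g_{xx}\le8$, and so $\mathsf g_{xy}\le8$ for $x,y\in O$.

Start the walk from the measure $(\sigma_y^2)_{y\in V}$, of mass $\Sigma$, and write $\Q$ for the resulting integral. Let $\mathsf t_x$ be the total time spent at $x$. Kac's moment formula \cite{FP}, summed over the starting point, gives
\[
\Q[\mathsf t_x]=1,\qquad\Q[\mathsf t_x\mathsf t_y]=2\mathsf g_{xy},\qquad\Q[\mathsf t_x^2\mathsf t_y]=4\mathsf g_{xx}\mathsf g_{xy}+2\mathsf g_{xy}^2.
\]
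Given the walk, let $(N_x)_{x\in S}$ be independent Poisson variables with means $\mathsf t_x$. Then
\[
\Q[N_x]=1,\qquad\Q[NN^\top]=I+2\mathsf g_{SS},\qquad\Q[N_x^2N_y]\lesssim\mathsf g_{xy}+\mathbf 1_{x=y}.
\]
Split the support of $N$ greedily into $J$ blocks of variance at most $2\delta$, all but the last of variance at least $\delta$. Then $J\le1+\delta^{-1}\sum_y\sigma_y^2N_y$. Let $N^1,\dots,N^J$ be the restrictions of $N$ to the blocks, and put
\[
\Gamma=\Q\Bigl[J\sum_{i\le J}N^i(N^i)^\top\Bigr].
\]
This has the required form, and $\Gamma_{xx}=\Q[JN_x^2]\lesssim1+\sum_y\mathsf g_{xy}\sigma_y^2\lesssim1$.

By Cauchy--Schwarz, $\Gamma\ge\Q[NN^\top]$ and $(\sum_{x\in S}X_x)^2\le\Sigma\,\Q[\langle N,X\rangle^2]$. Also $(\sum_{x\notin S}X_x)^2\le\Sigma\sum_{x\notin S}X_x^2/\sigma_x^2$. This gives the first half of (\ref{G1}). The second half follows by integrating
\begin{equation}\label{CS}
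\langle v,X\rangle^2\le2\delta\sum_xv_x^2X_x^2/\sigma_x^2 .
\end{equation}
Finally, $\mathsf g\le\operatorname{diag}(\sigma_x^{-2})$, so $\mathsf g\le2(\mathsf g_{SS}\oplus\mathsf g_{S^cS^c})\le2G$. Hence $G^{-1}\le2M$. Taking $c=\bar\psi$ and using (\ref{var}) gives (\ref{G2}).
\end{proof}

By (\ref{id}) and (\ref{G2}), the bound $\lambda T\gtrsim1$ will follow from
\begin{equation}\label{goal}
\nu(\Omega_m)\Var_\mu(f)\ \lesssim\sum_{\xi\in\Omega_{m-1}}\nu(\xi)\,\cB(f_\xi).
\end{equation}
The form $\cB$ need not be Markovian, so we also use a monotone norm. Put $\|X\|_G^2=\langle X,GX\rangle$ and $\|\psi\|_*=\sup\{\langle X,|\psi|\rangle:X\in\R_+^V,\ \|X\|_G\le1\}$. For $g\colon\Omega_j\to\R$, put
\[
|\nabla g|(\xi)=\min_{c\in\R}\|g_\xi-c\|_*,\qquad\cD(g)=\sum_{\xi\in\Omega_{j-1}}\nu(\xi)\,|\nabla g|(\xi)^2 .
\]
Since $G$ has non-negative entries, changing the signs of some coordinates of $X\in\R_+^V$ cannot increase $\|X\|_G$. Therefore $|\nabla g|(\xi)^2\le\cB(g_\xi)$. Moreover, for $X\in\R_+^V$,
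\begin{equation}\label{star}
\psi(x)^2\le G_{xx}\|\psi\|_*^2,\qquad
\sum_x\sigma_x^2\psi(x)^2\lesssim\|\psi\|_*^2,\qquad
\sum_xX_x\psi(x)^2\le\|GX\|_\infty\|\psi\|_*^2 .
\end{equation}
To see this, test $\|\psi\|_*$ against the vectors $\delta_x$, $(\sigma_x^2|\psi(x)|)_x$ and $(X_x|\psi(x)|)_x$. For the second use (\ref{G1}), and for the third use $2|\psi(x)\psi(y)|\le\psi(x)^2+\psi(y)^2$. Note that $G_{xx}\lesssim1$ unless $x$ is vacant.

\subsection{Systems of bounded variance}
Fix $Z\subset V$ and an order on $Z$. Given $\eta$, move a particle from the first $x\in Z$ with $\eta(x)>k_x$ to the first $y\in Z$ with $\eta(y)<k_y$. Repeat as long as possible, and call the result $\eta^*$.

\begin{lemma}[Annihilation]\label{ann}
Suppose that $\sigma_Z^2\le b$. With constants depending only on $b$, every $g\colon\Omega_j\to\R$ and every $\zeta\in\Omega_j$ satisfy
\[
\sum_{\eta\in\Omega_j}\nu(\eta)\bigl(g(\eta)-g(\eta^*)\bigr)^2\lesssim\cD(g),\qquad\sum_{\eta:\,\eta^*=\zeta}\nu(\eta)\lesssim\nu(\zeta).
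\]
\end{lemma}
\begin{proof}
Write $\eta\to\zeta$ if the procedure started at $\eta$ visits $\zeta$. Then $\zeta(x)$ lies between $k_x$ and $\eta(x)$, so log-concavity gives $\nu_x(\eta(x))/\nu_x(\zeta(x))\le\nu_x(k_x+\eta(x)-\zeta(x))/\nu_x(k_x)$. By Lemma \ref{lc}(a), for small $\eps=\eps(b)>0$,
\[
\sum_{\eta\to\zeta}\nu(\eta)e^{\eps\|\eta-\zeta\|_1}\le\nu(\zeta)\prod_{x\in Z}\bigl(1+C(b)\sigma_x^2\bigr)\lesssim\nu(\zeta).
\]
This gives the second claim. For the first, apply Cauchy--Schwarz along the path, with weight $e^{2\eps i}$ on the move made after $i$ steps. The sum is then at most a constant times $\sum_\zeta\nu(\zeta)(g(\zeta)-g(\zeta'))^2$, where $\zeta'$ is the successor of $\zeta$ if there is one. Write $\zeta=\xi+\delta_x$ and $\zeta'=\xi+\delta_y$. Since $\zeta(x)>k_x$, we have $\nu(\zeta)\le\nu(\xi)/q_x(k_x+1)\lesssim\sigma_x^2\nu(\xi)$. Since $k_y\ge1$, we have $G_{yy}\lesssim1$. Let $c_\xi$ attain the minimum in $|\nabla g|(\xi)$. By (\ref{star}), the sum is at most a constant times
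\[
\sum_\xi\nu(\xi)\sum_{x\in Z}\sigma_x^2\Bigl((g_\xi(x)-c_\xi)^2+|\nabla g|(\xi)^2\Bigr)\lesssim\cD(g).\qedhere
\]
\end{proof}

\begin{lemma}[Bounded variance]\label{small}
If $\Sigma\le b$, then (\ref{goal}) holds with a constant depending only on $b$.
\end{lemma}
\begin{proof}
We allow constants to depend on $b$. Let $\Omega^*$ be the set of $\eta\in\Omega_m$ with $\eta\ge k$ or $\eta\le k$. By Lemma \ref{lc}, $\nu(\Omega_m)\gtrsim1$ and $|m-k(V)|\lesssim1$. By Lemma \ref{ann} with $Z=V$, it suffices to prove
\begin{equation}\label{pairs}
\sum_{\eta,\eta'\in\Omega^*}\nu(\eta)\nu(\eta')\bigl(f(\eta)-f(\eta')\bigr)^2\lesssim\cD(f).
\end{equation}
We use complementary configurations, as in \cite{JS}. Join $\eta$ to $\eta'$ in boundedly many steps, moving particles from sites where $\eta>\eta'$ to sites where $\eta<\eta'$. To a step from $\xi+\delta_x$ to $\xi+\delta_y$, associate $\xi'=\eta+\eta'-\xi$. Then $\xi'(x),\xi'(y)\ge1$. Each coordinate of $\xi$ lies between those of $\eta$ and $\eta'$, so $\nu(\eta)\nu(\eta')\le\nu(\xi)\nu(\xi')$.

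The vectors $\eta-k$ and $\eta'-k$ have the same sign, and their sum $\xi+\xi'-2k$ has bounded $\ell^1$ norm. So each $(\xi,\xi')$ arises boundedly many times. With $c_\xi$ optimal for $|\nabla f|(\xi)$, the left side of (\ref{pairs}) is therefore at most a constant times
\[
\sum_{\xi,\xi'}\nu(\xi)\nu(\xi')\max_{x:\,\xi'(x)\ge1}(f_\xi(x)-c_\xi)^2
\lesssim\sum_\xi\nu(\xi)\Bigl(|\nabla f|(\xi)^2+\sum_{x\text{ vacant}}\rho_x(f_\xi(x)-c_\xi)^2\Bigr).
\]
Vacant sites have $\rho_x\le2\sigma_x^2$ by (\ref{int}), and (\ref{star}) completes the proof.
\end{proof}

\subsection{Bounded flows}
Fix $L\ge1$ and a sign $\vs\in\{+1,-1\}$. We construct a flow which fills ($\vs=+1$) or empties ($\vs=-1$) a set of sites. Put $s_y=\sigma_y^2\wedge L^2$ and $l_y=1\vee\sqrt{s_y}$.

\begin{lemma}[One site]\label{stein}
There are a universal $c_1\in(0,1)$ and functions $t_y\colon\Z_+\to\R_+$ such that, with $\bar\rho_y=\rho_y+2\vs c_1s_y/L$,
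\[
\vs\bigl(e^{\vs/L}t_y(j)-q_y(j)t_y(j-1)\bigr)\ge\vs(\bar\rho_y-j),\qquad t_y(j)\lesssim s_y+l_y|j-\rho_y|.
\]
If $y$ is vacant, then moreover $t_y(j)\lesssim\sigma_y^2(1+j)$.
\end{lemma}
\begin{proof}
We drop the index $y$. Let $C$ be a large universal constant.

Suppose first that $\sigma>CL$. Pick an integer $b$ with $11L\le\vs(b-\rho)\le12L$. With $n=\lfloor c_0\sigma/2\rfloor$, we have $\nu(b-n)/\nu(b)\le q(b)^n\le\nu(b)/\nu(b+n)$. By Lemma \ref{lc}, $|\log q(b)|\lesssim1/\sigma$, so $|\log q(b)|\le1/(2L)$ if $C$ is large. Put $t(j)=6L\,(\vs(b-j))_+$. Since $q$ is non-decreasing, $6L|e^{\vs/L}-e^{\vs/(2L)}|\ge1$ and $6e^{1/2}\le10$,
\[
\vs\bigl(e^{\vs/L}t(j)-q(j)t(j-1)\bigr)\ge\vs(b-j)-10L\ge\vs(\rho-j)+L .
\]
As $s=L^2$ and $l=L$, this case is settled.

Suppose now that $\sigma\le CL$. Let $\theta=\vs c_0/(2CL)$, and let $p(j)\propto e^{\theta j}\nu(j)$ have mean $\rho'$ and mode $k'$. The derivative of the mean in $\theta$ is the variance, so Lemma \ref{lc}(c) gives $\vs(\rho'-\rho)\asymp\sigma^2/L\asymp s/L$. The Stein kernel of $p$ is the non-negative function
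\[
\tau(j)=\sum_{i\ge0}(\rho'-j+i)\frac{p(j-i)}{p(j)}=\sum_{i\ge1}(j+i-\rho')\frac{p(j+i)}{p(j)} .
\]
The function $t=e^{-\theta}\tau$ satisfies $e^\theta t(j)-q(j)t(j-1)=\rho'-j$. Since $|\theta|\le1/L$, this gives the first inequality. To bound $\tau$, use the first sum if $j<k'$ and the second if $j\ge k'$. By log-concavity, the ratios are at most $p(k'\mp i)/p(k')$. Lemma \ref{lc}(a) then gives $\tau(j)\lesssim\sigma^2+l|j-\rho'|\lesssim s+l|j-\rho|$. For a vacant site, $q(1)\ge2$ forces $k'=0$, and the second sum gives $\tau(j)\lesssim\sigma^2(1+j)$.
\end{proof}

Let $W\subset V$. Vectors indexed by $W$ are extended by zero to $V$. For $X\colon\Z_+^W\to\R_+^W$, write
\[
\Xo(\zeta)=\sum_{y\in W}X_y(\zeta),\qquad\Xn(\zeta)=\sum_{y\in W}q_y(\zeta(y))\,X_y(\zeta-\delta_y).
\]

\begin{lemma}[Many sites]\label{flow}
Let $\beta\in(0,1)$. There is $X\colon\Z_+^W\to\R_+^W$ such that, with constants depending only on $\beta$, we have $\|X\|_G\lesssim1$, $\|GX\|_\infty\lesssim1$ and $\Xo\lesssim L$ everywhere, and
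\begin{equation}\label{drift}
\vs\bigl(e^{\vs/L}\Xo(\zeta)-\Xn(\zeta)\bigr)\gtrsim1
\qquad\text{whenever}\qquad
\vs\bigl(\zeta(W)-\rho_W\bigr)\le c_1\frac{\sigma_W^2\wedge L^2}{L}-\beta L .
\end{equation}
\end{lemma}
\begin{proof}
Sums run over $y\in W$; if $W$ is empty there is nothing to prove. Put $\alpha_y=s_y/l_y$, $s=\sum s_y$ and $\Theta=s/L+L$. Then $s\ge\sigma_W^2\wedge L^2$ and $\Theta\ge\sqrt s$. We write $D_y^2F(\zeta)=F(\zeta+\delta_y)+F(\zeta-\delta_y)-2F(\zeta)$.

\emph{Step 1: a convex function which dominates the $t_y$.}
Let $n_y$ be an integer closest to $\rho_y$. For $\zeta\in\R^W$, put $h_y=\sqrt{\alpha_y^2+(\zeta(y)-n_y)^2}$. By (\ref{int}), $|n_y-\rho_y|+|n_y-\bar\rho_y|\lesssim\alpha_y$. On $\Z_+^W$ we have
\begin{equation}\label{h}
t_y(\zeta(y))+|\zeta(y)-\bar\rho_y|\lesssim l_yh_y,\qquad l_yh_y\,D_y^2h_y\lesssim\alpha_y .
\end{equation}
The first bound follows from Lemma \ref{stein}. If $s_y\ge1$, the second holds because $l_y=\alpha_y$ and $D_y^2h_y\le D_y^2(h_y^2)/(2h_y)=1/h_y$. If $s_y<1$, then $l_y=1$ and $\alpha_y<1$, and the bound is clear at $\zeta(y)=n_y$. Elsewhere it follows from $0\le h_y-|\zeta(y)-n_y|\le\alpha_y^2/h_y$ and $h_y(\zeta\pm\delta_y)\ge\alpha_yh_y(\zeta)/2$.

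Extend $\Gamma$ by zero outside $S$, and let $\Gamma'=I+\Gamma$. For a constant $R\ge1$, define
\[
Y=\sqrt{R^2L^2+\langle h,\Gamma'h\rangle},\qquad\Phi=Y+\frac1L\sum l_yh_y .
\]
The matrix $\Gamma'$ is positive definite, with non-negative entries and bounded diagonal. So $\Phi$ is smooth and convex on $\R^W$, and $|\partial_y\Phi|\lesssim1$. Also $\Phi\ge\Theta$. By (\ref{G1}), $\langle\alpha,\Gamma'\alpha\rangle\lesssim s$, and therefore $\Phi(\bar\rho)\lesssim R\,\Theta$. Next,
\[
D_y^2Y\le\frac{D_y^2(Y^2)}{2Y}\le\frac{(\Gamma'h)_y\,D_y^2h_y+\Gamma'_{yy}}{Y}.
\]
Together with (\ref{h}), this gives, with constants independent of $R$,
\begin{equation}\label{second}
\sum l_yh_y\,D_y^2\Phi\ \lesssim\ \frac sL+\frac{\langle\alpha,\Gamma'h\rangle}{Y}+\frac{\sum l_yh_y}{RL}\ \lesssim\ \Theta+\frac\Phi R .
\end{equation}
Finally, the vector $t=(t_y(\zeta(y)))_y$ satisfies
\begin{equation}\label{tbound}
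\frac1L\sum t_y+\|t\|_G+\|Gt\|_\infty\lesssim\Phi .
\end{equation}
The first term is covered by (\ref{h}). In $\|t\|_G^2$, the saturated sites contribute $\lesssim\langle h,\Gamma h\rangle$, a vacant site contributes $\lesssim s_y+h_y^2$, and any other site contributes $\lesssim h_y^2$. For the last term, $(Gt)_y\le\sqrt{G_{yy}}\,\|t\|_G\lesssim\Phi$ unless $y$ is vacant. For vacant $y\in W$ we have $(Gt)_y\lesssim1+h_y$, and for vacant $y\notin W$ we have $(Gt)_y=0$.

\emph{Step 2: a Lyapunov function.}
Let $\Psi=\Psi_0+\eps\Phi$, where $\Psi_0(\zeta)=\vs\sum(\bar\rho_y-\zeta(y))$. For small $\eps$ we have $\frac12\le-\vs\,\partial_y\Psi\le\frac32$. Let $\cS$ be the generator on $\Z_+^W$ with birth rates $b_y=e^{\vs/L}t_y(\zeta(y))$ and death rates $d_y=q_y(\zeta(y))t_y(\zeta(y)-1)$. Then
\[
\cS\Psi=\sum(b_y-d_y)\bigl(\Psi(\zeta)-\Psi(\zeta-\delta_y)\bigr)+\sum b_yD_y^2\Psi .
\]
By Lemma \ref{stein} and the sign of $\partial_y\Psi$, replacing $b_y-d_y$ with $\bar\rho_y-\zeta(y)$ can only increase this. By convexity, $\Psi(\zeta)-\Psi(\zeta-\delta_y)$ differs from $\partial_y\Psi(\zeta)$ by at most $D_y^2\Psi$, and $\sum(\bar\rho_y-\zeta(y))\partial_y\Psi(\zeta)\le\Psi(\bar\rho)-\Psi(\zeta)$. Using (\ref{h}) and (\ref{second}), we get, for a universal $C$,
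\[
\cS\Psi\le-\Psi+C\eps\bigl(R\,\Theta+\Phi/R\bigr).
\]
In the region of (\ref{drift}), $\Psi_0\ge c_1s/L+\beta L\ge(c_1\wedge\beta)\Theta$, and in particular $\eps\Phi\le\Psi$. Choose $R$ large and then $\eps=\eps(\beta)$ small. In that region we then have $\cS\Psi\le-\Psi/2$ and $\Psi\ge\beta$.

\emph{Step 3: the flow.}
Put $X(\zeta)=0$ if $\Psi_0(\zeta)<-1$. Otherwise put
\[
X_y(\zeta)=t_y(\zeta(y))\,\Bigl|\log\frac{3+\Psi(\zeta+\delta_y)}{3+\Psi(\zeta)}\Bigr|\ \le\ \frac{3\,t_y(\zeta(y))}{2\eps\Phi(\zeta)} .
\]
The three upper bounds follow from (\ref{tbound}), since $G$ has non-negative entries. In the region of (\ref{drift}), concavity of the logarithm gives
\[
\vs\bigl(e^{\vs/L}\Xo-\Xn\bigr)=-\cS\log(3+\Psi)\ge\frac{-\cS\Psi}{3+\Psi}\ge\frac\beta8 .\qedhere
\]
\end{proof}

We now let a set $Z$ exchange particles with its complement along this flow. For $g\colon\Omega_{m-1}\to\R$, write $p_Z(j)=\|g\,\mathbf 1_{\eta(Z)=j}\|^2$.

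\begin{lemma}[Tail bound]\label{tail}
Let $b\ge1$, $\beta\in(0,1)$, $K\ge1/c_0$ and $L=K\ell_Z$. Suppose that the integer $j_0$ satisfies
\begin{equation}\label{j0}
\nu_Z(j_0)\ge\frac1{b\,\ell_Z},\qquad\vs(\rho_Z-j_0)\le c_1\frac{(\Sigma-\sigma_Z^2)\wedge L^2}{L}-\beta L-2 .
\end{equation}
Suppose also that $\ell_Z^2\max_{z\in Z}G_{zz}\le b$, or that $Z$ is a single vacant site and $j_0=0$. Then, with a constant depending only on $b,\beta,K$,
\[
\sum_{j:\ \vs(j-j_0)>0}p_Z(j)\ \lesssim\ \ell_Z\,p_Z(j_0)+\|g\|\sqrt{\cD(g)}+\cD(g).
\]
\end{lemma}
\begin{proof}
Write $q=q_Z$. Take $X$ from Lemma \ref{flow} with $W=V\setminus Z$, and view it as a function of configurations on $V$. If $\eta\in\Omega_{m-1}$ and $j=\eta(Z)$, then $\eta(W)-\rho_W=\rho_Z-j-\frac32$. So (\ref{drift}) applies whenever $\vs(j-j_0)\ge0$. For $u\colon\Z_+\to\R_+$, (\ref{efron}) gives
\begin{align}
\mathcal I&:=\sum_{\xi\in\Omega_{m-2}}\nu(\xi)\,u(\xi(Z))\sum_{z\in Z,\,y\in W}\chi(\xi,z)X_y(\xi)\bigl(g_\xi(z)^2-g_\xi(y)^2\bigr)\notag\\
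&\phantom{:}=\sum_{\eta\in\Omega_{m-1}}\nu(\eta)g(\eta)^2\Bigl[q(j)u(j-1)\Xo(\eta)-u(j)\Xn(\eta)\Bigr],\qquad j=\eta(Z).\label{I}
\end{align}
We choose $u$ as follows, with $u=0$ outside the stated range:
\begin{align*}
\vs=+1:&\qquad w(j)=\prod_{i=j_0+1}^{j}\bigl(1\wedge e^{-1/L}q(i)\bigr),&u(j)&=\frac{w(j+1)}{q(j+1)}\quad(j\ge j_0);\\
\vs=-1:&\qquad w(j)=\prod_{i=j+1}^{j_0}\Bigl(1\wedge\frac{e^{-1/L}}{q(i)}\Bigr),&u(j)&=w(j)\quad(0\le j<j_0).
\end{align*}
As $q$ is non-decreasing, in both cases $w(j)=e^{-|j'-j_0|/L}\nu_Z(j_0)/\nu_Z(j')$ for some $j'$. By Lemma \ref{lc}(a), $j_0$ is within $O(\ell_Z)$ of the mode. The same lemma and $L\ge\ell_Z/c_0$ then give $w\gtrsim1$.

If $\vs(j-j_0)>0$, then $\vs$ times the bracket in (\ref{I}) is at least $e^{-1}w(j)\,\vs(e^{\vs/L}\Xo-\Xn)\gtrsim1$. If $\vs(j-j_0)<0$, the bracket vanishes. If $j=j_0$, its absolute value is at most $e\Xo\lesssim\ell_Z$; for $\vs=+1$ this uses (\ref{drift}) to bound $\Xn$. It remains to show that $|\mathcal I|\lesssim\|g\|\sqrt{\cD(g)}+\cD(g)$.

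Put $\Lambda=1+\ell_Z^2\max_{z\in Z}G_{zz}$. By (\ref{star}) and the bounds on $X$, for $z\in Z$,
\[
\sum_yX_y|g_\xi(z)-g_\xi(y)|\lesssim\sqrt\Lambda\,|\nabla g|(\xi),\qquad
\sum_yX_y\bigl(g_\xi(z)-g_\xi(y)\bigr)^2\lesssim\Lambda\,|\nabla g|(\xi)^2 .
\]
We have $\Lambda u\lesssim1$: indeed $u\le1$, and in the vacant case $u\le1/q(1)\lesssim\sigma_Z^2$. Also $q(j)u(j-1)\le1$, so (\ref{efron}) gives $\sum_{\xi,z}\nu(\xi)u(\xi(Z))\chi(\xi,z)g_\xi(z)^2\le\|g\|^2$. The bound on $\mathcal I$ now follows from $|A^2-B^2|\le2|A||A-B|+(A-B)^2$ and Cauchy--Schwarz.
\end{proof}

\subsection{Lower bound on the Poincar\'e constant}\label{s:boch}
Let $I_Z=\{j:\nu_Z(j)\ge\frac12\max\nu_Z\}$. All points of this interval are within $O(\ell_Z)$ of $\rho_Z$. Fix a universal $K\ge1/c_0$ such that $|j-\rho_Z|+2\le c_1K\ell_Z/2$ on $I_Z$. Call a set or a site $Z$ \emph{light} if $\Sigma\ge2K^2\ell_Z^2$, and \emph{heavy} otherwise.

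By Lemma \ref{small}, we may assume that $\Sigma\ge\Sigma_0$ for a large universal $\Sigma_0\ge2K^2$. Then all sets of variance at most $1$ are light. There are at most $2K^2$ heavy sites, and each has $\sigma_z^2\asymp\Sigma$.

Define $(a_xf)(\xi)=f(\xi+\delta_x)$. Its adjoint for $\langle\cdot,\cdot\rangle_\nu$ is $(a_x^*g)(\eta)=q_x(\eta(x))g(\eta-\delta_x)$. Let $\Delta_x$ also denote multiplication by $\Delta_x(\eta(x))\ge0$. Then
\begin{equation}\label{comm}
a_xa_y=a_ya_x,\qquad a_xa_y^*=a_y^*a_x+\mathbf 1_{x=y}\,\Delta_x .
\end{equation}

\begin{lemma}[Curvature estimates]\label{kill}
Let $g\colon\Omega_{m-1}\to\R$.
\begin{itemize}
\item[(i)] If $z\notin S$ is light, then $\|g\|^2\lesssim\cD(g)+\sigma_z^2\langle g,\Delta_zg\rangle_\nu$.
\item[(ii)] If $Z\subset S$ and $\sigma_Z^2\le2\delta$, then $\|g\|^2\lesssim\cD(g)+\|g\,\mathbf 1_{\eta=k\text{ on }Z}\|^2$.
\item[(iii)] If $z\ne z'$ are heavy, then $\|g\|^2\lesssim\cD(g)+\Sigma\,\langle g,(\Delta_z+\Delta_{z'})g\rangle_\nu$.
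\end{itemize}
\end{lemma}
\begin{proof}
In case (i) put $Z=\{z\}$. In cases (i) and (ii), $Z$ is light, so $\Sigma-\sigma_Z^2\ge K^2\ell_Z^2$. Lemma \ref{tail} applies with $\beta=c_1/2$ and both signs, for every $j_0\in I_Z$ (for $j_0=0$ if $z$ is vacant). Adding the two tails and absorbing the cross term, we obtain
\begin{equation}\label{trace}
\|g\|^2\lesssim\cD(g)+\ell_Z\,p_Z(j_0).
\end{equation}

(i) For vacant $z$, combine (\ref{trace}) and (\ref{thin}). Otherwise $\ell_z\asymp\sigma_z$. Write $I_z=[j_-,j_+]$. We have $q_z(j_-)\le1$ and $q_z(j_++1)^{j_++1-k_z}\ge2$. Hence $\sum_{j\in I_z}\Delta_z(j)=q_z(j_++1)-q_z(j_-)\gtrsim1/\sigma_z$. Average (\ref{trace}) over $j_0\in I_z$ with weights proportional to $\Delta_z(j_0)$.

(ii) The mode of $\nu_Z$ is $k(Z)$, so (\ref{trace}) holds with $j_0=k(Z)$. If $\eta(Z)=k(Z)$, then $\eta^*=k$ on $Z$. Lemma \ref{ann} concludes.

(iii) Let $Z=\{z,z'\}$ and $\beta=c_0/(8K)$. If $\Sigma_0$ is large, (\ref{j0}) holds with a universal $b$ whenever $c_0\sigma_Z/4\le\vs(j_0-\rho_Z)\le c_0\sigma_Z/2$. Averaging Lemma \ref{tail} over these $j_0$, for both signs, gives
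\[
\|g\|^2\lesssim\cD(g)+\sum_{n:\,|n-\rho_Z|\le c_0\sigma_Z/2}p_Z(n).
\]
Let $A=a_z-a_{z'}$. By (\ref{comm}), $AA^*=A^*A+\Delta_z+\Delta_{z'}$. By (\ref{star}), $\Sigma\|Ag\|^2\lesssim\cD(g)$. The non-negative operator $AA^*$ leaves the configuration outside $Z$ unchanged. So it suffices to show that $AA^*\gtrsim1/\Sigma$ on functions of $n$ particles on $Z$, for $n$ as in the last sum.

The map $A$ sends the functions of $n+1$ particles onto those of $n$ particles, and its kernel consists of the constants. So the least eigenvalue of $AA^*$ is the spectral gap of $A^*A$ with $n+1$ particles. This is the gap of a birth-and-death chain on $\{0,\dots,n+1\}$ with the log-concave invariant law $\theta(j)=\nu_z(j)\nu_{z'}(n+1-j)/\nu_Z(n+1)$. The edge $\{j,j+1\}$ has conductance
\[
q_z(j+1)\,\theta(j+1)=q_{z'}(n+1-j)\,\theta(j).
\]
Either $j+1\ge\rho_z-c_0\sigma_z/2$ or $n+1-j\ge\rho_{z'}-c_0\sigma_{z'}/2$. By Lemma \ref{lc} and monotonicity, the corresponding factor $q$ is $\gtrsim1$. So the conductance is $\gtrsim\theta(j)\wedge\theta(j+1)$.

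Lemma \ref{lc} also gives $\theta\lesssim\nu_z$, so $\max\theta\gtrsim\Sigma^{-1/2}$ by Chebyshev's inequality. By log-concavity, the tail of $\theta$ which starts at $j$ and points away from the mode has mass at most $\theta(j)/\max\theta\lesssim\sqrt\Sigma\,\theta(j)$. Cheeger's inequality for the conductances $\theta(j)\wedge\theta(j+1)$ now gives a gap $\gtrsim1/\Sigma$.
\end{proof}

\begin{proof}[Proof of (\ref{goal})]
Write $\cB$ also for the symmetric matrix of the form (\ref{G2}). Then $\cB\psi=G^{-1}(\psi-c)$, where $c$ is the optimal constant, and the coordinates of $\cB\psi$ sum to zero. Let $H=\sum_{x,y}\cB_{xy}a_x^*a_y$, so that
\[
\langle g,Hg\rangle_\nu=\sum_\xi\nu(\xi)\cB(g_\xi)\ge\cD(g).
\]
On $\Omega_m$, the kernel of $H$ consists of the constants. Let $\gamma$ be its least positive eigenvalue, with eigenfunction $f$. We must show that $\gamma\gtrsim1$.

For $\xi\in\Omega_{m-1}$ put $U(\xi)=\cB f_\xi\in\R^V$. Applying $a_x$ to $\gamma f=Hf$ and using (\ref{comm}), we get
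\[
\gamma\,a_xf=H\,a_xf+\Delta_xU_x .
\]
Take the product with $U_x$ and sum over $x$. We have $a_xf=(GU)_x+c$ for a function $c$ that does not depend on $x$, and its contribution cancels because $\sum_xU_x=0$. With $U_v=\sum_xv_xU_x$, we obtain the Bochner identity
\begin{equation}\label{boch}
\gamma\mathcal Q=\int\langle U_v,HU_v\rangle_\nu\,\omega(dv)+\sum_{z\notin S}\frac{\langle U_z,HU_z\rangle_\nu}{\sigma_z^2}+\sum_{x\in V}\langle U_x,\Delta_xU_x\rangle_\nu ,
\end{equation}
where
\[
\mathcal Q=\sum_\xi\nu(\xi)\|U(\xi)\|_G^2=\int\|U_v\|^2\omega(dv)+\sum_{z\notin S}\frac{\|U_z\|^2}{\sigma_z^2}=\langle f,Hf\rangle_\nu>0 .
\]
All terms in (\ref{boch}) are non-negative. Write $\mathcal Q=\mathcal Q_1+\mathcal Q_2$, where $\mathcal Q_2$ is the contribution of the heavy sites.

If $\xi=k$ on the support of $v$, then (\ref{CS}) and (\ref{thin}) give $U_v(\xi)^2\lesssim\sum_xv_x^2\Delta_x(\xi(x))U_x(\xi)^2$. So Lemma \ref{kill}(ii) yields
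\[
\|U_v\|^2\lesssim\langle U_v,HU_v\rangle_\nu+\sum_xv_x^2\langle U_x,\Delta_xU_x\rangle_\nu .
\]
Integrate this, using $\int v_x^2\,\omega(dv)=\Gamma_{xx}\lesssim1$. Apply Lemma \ref{kill}(i) to $U_z$ for each light $z\notin S$. By (\ref{boch}), we get $\mathcal Q_1\lesssim\gamma\mathcal Q$.

Since $\sum_xU_x=0$, we have pointwise
\[
\max_{z\text{ heavy}}|U_z|\le\Bigl|\sum_{y\text{ light}}U_y\Bigr|+\sum_{z\ne z'\text{ heavy}}|U_z|\wedge|U_{z'}| .
\]
By (\ref{G1}), the first term has squared norm $\lesssim\Sigma\mathcal Q_1$. For $g=|U_z|\wedge|U_{z'}|$, monotonicity of $\|\cdot\|_*$ gives $|\nabla g|\le|\nabla U_z|+|\nabla U_{z'}|$. So Lemma \ref{kill}(iii) and (\ref{boch}) give $\|g\|^2\lesssim\Sigma\gamma\mathcal Q$. There are boundedly many heavy sites, each of variance $\asymp\Sigma$, so $\mathcal Q_2\lesssim\gamma\mathcal Q$. Altogether $\mathcal Q\lesssim\gamma\mathcal Q$, that is, $\gamma\gtrsim1$.
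\end{proof}

\subsection{Matching upper bound}\label{s:up}
The linear test functions of \cite{HS} do not detect the hitting time, so we use exponential ones. For disjoint non-empty $A,B\subset V$, put
\[
\capa(A,B)=\min\{\varphi\,\cE_P(\psi):\psi|_A=0,\ \psi|_B=1\},\qquad\mathsf v(A)=\sigma_A^2+\mathbf 1_{A\cap O\ne\emptyset}.
\]
The minimizer takes values in $[0,1]$.

\begin{lemma}[Capacities]\label{cap}
We have $\lambda\cdot(\mathsf v(A)\wedge\mathsf v(B))\lesssim\capa(A,B)$.
\end{lemma}
\begin{proof}
For $u\colon V\to(0,\infty)$, let $f(\eta)=\prod_xu(x)^{\eta(x)}$, and let $\mu_j^u$ be the law on $\Omega_j$ proportional to $f^2\nu$. Multiplying $u$ by a constant does not change these laws. We normalize $u$ so that $f^2\nu$ gives the same mass to $\Omega_{m-1}$ and $\Omega_m$. Since $f_\xi=f(\xi)u$, (\ref{id}) gives $\cE_{\zrp(P,\mathbf r,m)}(f)=\varphi\cE_P(u)\,\mu(f^2)$. Moreover,
\[
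\frac{\Var_\mu(f)}{\mu(f^2)}=1-\Bigl(\sum_\eta\sqrt{\mu(\eta)\mu_m^u(\eta)}\Bigr)^2\ge d_{\textsc{tv}}(\mu,\mu_m^u)^2 .
\]

Let $\eps\le\frac16$ be a small universal constant. Call $D\subset V$ a \emph{donor} if $\mu(\eta(D)\ge1)\ge2\eps$. Let $D$ be a donor, let $R$ be non-empty and disjoint from $D$, and let $\psi$ be the minimizer for $\capa(D,R)$. Take $u\propto1-t+t\psi$. As $t\uparrow1$, $\mu_m^u(\eta(D)\ge1)\to0$. So $d_{\textsc{tv}}(\mu,\mu_m^u)=\eps$ for some $t\in(0,1)$. This $u$ takes constant values $u_D\le u_R$ on $D$ and $R$, and
\begin{equation}\label{test}
\eps^2\lambda\le(u_R-u_D)^2\,\capa(D,R).
\end{equation}

To estimate these values, let $Z\in\{D,R\}$. The normalization gives
\[
u_Z^2\,\mu_{m-1}^u(\eta(Z)=i)=q_Z(i+1)\,\mu_m^u(\eta(Z)=i+1).
\]
Sum over $i\le j$, or over $i\ge j$, and apply Efron's theorem to the tilted weights. With $F(j)=\mu_m^u(\eta(Z)\le j)$ and $\bar F(j)=\mu_m^u(\eta(Z)\ge j)$, we get
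\begin{equation}\label{F}
u_Z^2F(j)\le q_Z(j+1)F(j+1),\qquad u_Z^2\bar F(j)\ge q_Z(j+1)\bar F(j+1).
\end{equation}
Put $\mathsf v=\mathsf v(A)\wedge\mathsf v(B)$.

\emph{Case 1: $\mathsf v$ exceeds a large universal constant.}
Let $Z\in\{A,B\}$, $n=\lfloor c_0\sigma_Z/2\rfloor$, $j=\lfloor\rho_Z\rfloor+n$ and $j'=\lceil\rho_Z\rceil-n$. By Efron's theorem and Lemma \ref{lc}(b),
\[
\mu(\eta(Z)\le j)\ge\nu\bigl(\eta(Z)\le j,\ \eta(V)\ge m\bigr)\ge\nu\bigl(\rho_Z\le\eta(Z)\le j\bigr)\,\nu\bigl(\eta(Z^c)\ge\rho_{Z^c}-\tfrac12\bigr)\gtrsim1 .
\]
In the same way, $\mu(\eta(Z)\ge j')\ge\nu(j'\le\eta(Z)\le\rho_Z-1)\,\nu(\eta(Z^c)\le\rho_{Z^c}+\frac12)\gtrsim1$. Lemma \ref{lc}(b) also shows that $j'\ge n\ge1$. So for small $\eps$, $A$ is a donor, and with $(D,R)=(A,B)$ we have $F(j),\bar F(j')\gtrsim1$. Multiplying $n$ consecutive instances of (\ref{F}) gives
\[
1\lesssim\frac{\nu_Z(j'-n)}{\nu_Z(j')}\,\bar F(j')\le u_Z^{2n}\le\frac{\nu_Z(j)}{\nu_Z(j+n)F(j)}\lesssim1 .
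\]
Hence $|u_Z-1|\lesssim1/\sigma_Z\lesssim\mathsf v^{-1/2}$ for both sets, and (\ref{test}) concludes.

\emph{Case 2: $\mathsf v\lesssim1$.}
Call $R$ a \emph{receiver} if there is $j$ with $\mu(\eta(R)\le j)\ge\frac12$ and $q_R(j+1)\le C/\mathsf v$, where $C$ is a large universal constant. For a receiver, (\ref{F}) gives $u_R^2\lesssim1/\mathsf v$. By (\ref{test}), it suffices to find a donor $D$ and a disjoint receiver $R$ with $\capa(D,R)\le4\capa(A,B)$.

If $A$ is not a donor, then it is a receiver, with $j=0$. This is clear if $q_A(1)\le4$. Otherwise the bound $\nu_A(i)\le q_A(1)^{-i}$ gives $\rho_A<\frac12$ and $\mathsf v(A)=\sigma_A^2\lesssim1/q_A(1)$. The same applies to $B$.

Let $\psi$ be the minimizer for $\capa(A,B)$, and put $A'=\{\psi<\frac12\}$, $B'=\{\psi\ge\frac12\}$. Truncating $2\psi$ shows that $\capa(A,B')$ and $\capa(A',B)$ are at most $4\capa(A,B)$. Since $m\ge1$, one of $A',B'$ is a donor. Next, let $j$ be a median of $\eta(A')$ under $\mu$, so that $m-j$ is a median of $\eta(B')$. Splitting the sum $\nu(\Omega_{m+1})=\sum_i\nu_{A'}(i)\nu_{B'}(m+1-i)$ into $i>j$ and $i\le j$ gives
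\[
\nu(\Omega_{m+1})\le\Bigl(\frac1{q_{A'}(j+1)}+\frac1{q_{B'}(m-j+1)}\Bigr)\nu(\Omega_m).
\]
By Lemma \ref{lc}, $\nu(\Omega_{m+1})\gtrsim\nu(\Omega_m)$. So one of $A',B'$ is a receiver.

If exactly one of $A,B$ is a donor, use the pair $\{A,B\}$. Otherwise both are donors or both are receivers, and one of the pairs $\{A,B'\}$, $\{A',B\}$ works.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\psi$ have median $0$ under $\pi_\star$. Then $B=\{\psi\le0\}$ has $\sigma_B^2\ge\Sigma/2\ge\frac18$. We use the usual dyadic truncation. For $i\in\Z$, put $A_i=\{\psi\ge2^i\}$ and $\psi_i=(\psi\vee2^{i-1})\wedge2^i$. If $A_i$ is non-empty, then $B\subset A_{i-1}^c$ and Lemma \ref{cap} give
\[
\lambda\,\sigma_{A_i}^2\lesssim\capa(A_{i-1}^c,A_i)\le4^{1-i}\varphi\,\cE_P(\psi_i).
\]
Since $\sum_i\cE_P(\psi_i)\le\cE_P(\psi)$, we get $\lambda\sum_x\sigma_x^2\psi_+(x)^2\lesssim\varphi\cE_P(\psi)$. If $x\in O$ and $\psi(x)>0$, Lemma \ref{cap} for $\{x\}$ and $B$ gives $\lambda\psi(x)^2\lesssim\varphi\cE_P(\psi)$. The same bounds hold for $-\psi$, and $\bar\psi^2\le4\sum_x\sigma_x^2\psi(x)^2$. By (\ref{var}), $\lambda T\lesssim1$. The reverse inequality follows from (\ref{id}), (\ref{G2}) and (\ref{goal}).
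\end{proof}

\end{document}
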